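\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}
\newtheorem{proposition}{Proposition}

\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title{Packing number of common spanning sets of two matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \textit{common spanning set} of two matroids on the same ground set is a set that contains a base of each. Let $g(k)$ be the number of disjoint common spanning sets that can be guaranteed when each matroid has $k$ disjoint bases. Aharoni and Berger [{\em Trans. Amer. Math. Soc., 2006}] proved that $g(k)\geq\lfloor k/2\rfloor$, and this has remained the best general bound. We prove that $g(k)\geq k-63k^{2/3}$, with no restriction on the ranks or on the size of the ground set. The sets can be found in deterministic polynomial time. Since $g(k)\leq k$, this determines the packing number asymptotically for every pair of matroids.
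\end{abstract}

\section{Introduction}

A set is \textit{spanning} in a matroid if it contains a base. All matroids in this paper are finite, and loops are allowed. For a matroid $M$ of positive rank, let $\kappa(M)$ be the maximum number of disjoint bases. For two such matroids $M_1,M_2$ on a ground set $E$, the \textit{packing number} $\kappa(M_1,M_2)$ is the maximum number of disjoint subsets of $E$ that are spanning in both. Clearly
$$\kappa(M_1,M_2)\leq\min\{\kappa(M_1),\kappa(M_2)\}.$$

Equality holds for partition matroids, by Gupta's theorem \cite{Gupta} on disjoint edge covers of bipartite graphs. It holds more generally for strongly base orderable matroids, by a result of Davies and McDiarmid \cite{DM}. For arbitrary matroids it can fail, and B\'erczi and Schwarcz \cite{BS} showed that even deciding whether $E$ splits into two common bases takes exponentially many oracle queries. This leads to the question of how large the gap can be. Let $g(k)$ be the minimum of $\kappa(M_1,M_2)$ over all pairs with $\kappa(M_1),\kappa(M_2)\geq k$. Aharoni and Berger \cite{AB} studied this parameter in 2006 and proved that
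$$g(k)\geq\lfloor k/2\rfloor.$$
C\u{a}linescu, Chekuri and Vondr\'ak \cite{CCV} considered the packing problem for polymatroids, and obtained a bound that loses a factor logarithmic in the rank. Very recently, B\'erczi, Chandrasekaran, Chekuri, Liu and Ravi \cite{BCCLR} gave a polynomial-time algorithm that finds $\lfloor k/d\rfloor$ disjoint common spanning sets of $d$ matroids. For two matroids this is again $\lfloor k/2\rfloor$, so the following problem has stayed open.

\begin{problem}\label{prob}
What is the asymptotic value of $g(k)/k$? In particular, is the factor $2$ in the bound of Aharoni and Berger necessary?
\end{problem}

More is known about covering by common independent sets. Suppose that each of two matroids can be covered by $k$ independent sets. Arndt, Moseley, Pruhs, Swamy and Zlatin \cite{AMPSZ} showed that $(1+o(1))k$ common independent sets cover $E$ when $k/\log|E|\to\infty$. This extends a result of Montgomery and Sauermann \cite{MS} on Rota's basis conjecture. Matroid duality does not turn such results into packing results. The complements of $t$ disjoint spanning sets are independent in the dual, but they cover each element at least $t-1$ times rather than once.

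We settle Problem \ref{prob} by showing that no constant factor is lost.

\begin{theorem}\label{main}
For every integer $k\geq2$,
$$k-63k^{2/3}\leq g(k)\leq k-1.$$
Moreover, given rank oracles for two matroids that each have $k$ disjoint bases, at least $k-63k^{2/3}$ disjoint common spanning sets can be found in deterministic polynomial time.
\end{theorem}

\begin{remark}
The new part of Theorem \ref{main} is the lower bound, and the constant $63$ is not optimized. Taking $k=\min\{\kappa(M_1),\kappa(M_2)\}$ gives $\kappa(M_1,M_2)=(1-O(k^{-1/3}))k$ for every pair of matroids. In particular, the approximation ratio of the algorithm tends to $1$ as the optimum grows.
\end{remark}

A graphic matroid and a partition matroid give the following special case.

\begin{corollary}
Let $G$ be an edge-colored multigraph with $k$ edge-disjoint spanning trees in which every color appears at least $k$ times. Then $G$ has at least $k-63k^{2/3}$ edge-disjoint connected spanning subgraphs, each of which contains every color.
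\end{corollary}

The proof rests on two rounding theorems, both phrased in terms of the criterion for packing bases of one matroid. For a matroid $M$ on $S$ with rank function $r$, put
$$h_M(X)=r(S)-r(S\setminus X)\qquad(X\subseteq S).$$
For a real number $q$, we call a nonnegative vector $z$ \textit{$q$-spanning} in $M$ if
\begin{equation}\label{eq:span}
z(X)\geq q\,h_M(X)\qquad\text{for every }X\subseteq S,
\end{equation}
where $z(X)=\sum_{e\in X}z_e$. Coordinates of $z$ outside $S$ are ignored. A set $U$ is $q$-spanning if its indicator vector $\one_U$ is. The base packing theorem of Edmonds, which extends the tree packing theorem of Nash-Williams \cite{NW} and Tutte \cite{Tutte}, then reads as follows.

\begin{theorem}[\cite{Edmonds}]\label{edmonds}
Let $q$ be a positive integer. A set $U$ contains $q$ disjoint bases of $M$ if and only if $U$ is $q$-spanning in $M$.
\end{theorem}

In particular, the $1$-spanning sets are the spanning sets. Our first tool halves a set in two matroids at once, at a constant cost.

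\begin{theorem}\label{halving}
If $U$ is $q$-spanning in both $M_1$ and $M_2$, then $U$ can be partitioned into two sets, each of which is $(q/2-4)$-spanning in both $M_1$ and $M_2$.
\end{theorem}

Repeated halving alone loses a constant factor, because the additive cost matters once the parts contain only a few bases. Our second tool produces a set that spans two matroids exactly, and it charges the whole error to the complement of that set.

\begin{theorem}\label{rounding}
Let $N_1,N_2,M_1,M_2$ be matroids on $E$, and let $s$ be a positive integer. Suppose that $x\in[0,1]^E$ is $(1+1/s)$-spanning in $N_1$ and $1$-spanning in $N_2$, and that $\one_E-x$ is $q$-spanning in $M_1$ and $M_2$. Then there is a set $J$, spanning in $N_1$ and $N_2$, such that $E\setminus J$ is $(q-12s)$-spanning in $M_1$ and $M_2$.
\end{theorem}

\begin{remark}
Both proofs use two known devices. Matroids are split along tight sets, as in the iterative refinement of Linhares, Olver, Swamy and Zenklusen \cite{LOSZ}. Constraints with few fractional variables are discarded, as in the theorem of Beck and Fiala \cite{BF}. The usual obstacle to rounding in two matroids is a long alternating path, which has many variables but only one degree of freedom. Earlier rounding results for two matroids accept a small multiplicative loss \cite{CVZ} or an additive error logarithmic in $|E|$ \cite{Fair}. In Theorem \ref{rounding} we impose the two spanning conditions at slightly different levels. The values along an alternating path then drift by $1/s$ every two steps, so long paths cannot occur. We apply this theorem to remove the sets in batches, a scheme also used for covering in \cite{AMPSZ}.
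\end{remark}

We do not determine the order of $k-g(k)$. It may be that $g(k)=k-1$ for all $k\geq2$.

\vspace{0.2cm}

\noindent{\bf Organization:} Section \ref{sec:tools} contains the proofs of Theorem \ref{halving} and Theorem \ref{rounding}. Theorem \ref{main} is derived from them in Section \ref{sec:main}.

\section{Proofs of Theorem \ref{halving} and Theorem \ref{rounding}}\label{sec:tools}

Let $M$ be a matroid on $S$. The function $h_M$ is nonnegative and integer-valued. It is supermodular because the rank function is submodular. For a nonempty proper subset $X$ of $S$, to \textit{split $M$ along $X$} is to replace $M$ by the contraction $M'=M/(S\setminus X)$ on $X$ and the restriction $M''=M|(S\setminus X)$ on $S\setminus X$. The definitions give
\begin{equation}\label{eq:minors}
h_{M'}(Y)=h_M(Y)\quad(Y\subseteq X),\qquad
h_{M''}(Y)=h_M(X\cup Y)-h_M(X)\quad(Y\subseteq S\setminus X).
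\end{equation}
A set is \textit{tight} if it satisfies \eqref{eq:span} with equality.

\begin{lemma}\label{basic}
Let $M'$ and $M''$ be obtained by splitting $M$ along $X$.
\begin{enumerate}[(a)]
\item If $z$ is $q$-spanning in $M'$ and in $M''$, then it is $q$-spanning in $M$.
\item If $z$ is $q$-spanning in $M$, then it is $q$-spanning in $M'$. If in addition $X$ is tight, then $z$ is $q$-spanning in $M''$.
\item If $z,z'\in[0,1]^S$ differ in at most $m$ coordinates and $z$ is $q$-spanning in $M$, then $z'$ is $(q-m)$-spanning in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $q>0$, since otherwise all three statements are trivial.

For $Y\subseteq S$, supermodularity and \eqref{eq:minors} give
$$h_M(Y)\leq h_M(Y\cap X)+h_M(X\cup Y)-h_M(X)=h_{M'}(Y\cap X)+h_{M''}(Y\setminus X).$$
This implies (a).

The first assertion of (b) is immediate from \eqref{eq:minors}. If $X$ is tight and $Y\subseteq S\setminus X$, then
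$$z(Y)=z(X\cup Y)-z(X)\geq q\,h_M(X\cup Y)-q\,h_M(X)=q\,h_{M''}(Y).$$

For (c), the inequality for $Y$ is trivial when $h_M(Y)=0$. Otherwise $h_M(Y)\geq1$, and
$$z'(Y)\geq q\,h_M(Y)-m\geq(q-m)h_M(Y).\qedhere$$
\end{proof}

A \textit{refinement} of $M$ is a family of matroids obtained from $\{M\}$ by repeated splitting. Its members are called \textit{pieces}, and their ground sets partition $S$. By Lemma \ref{basic}(a), a vector that is $q$-spanning in every piece is $q$-spanning in $M$.

\subsection{Proof of Theorem \ref{halving}}

\begin{proof}
We round the vector $\frac12\one_U$ to an integral vector $y$. There are four requirements: each of $y$ and $\one_U-y$ should be $(q/2)$-spanning in each of $M_1$ and $M_2$. For each requirement we keep a separate refinement of its matroid, whose pieces are either \textit{active} or \textit{retired}. Each element of $E$ is either \textit{free} or \textit{fixed} at a value in $\{0,1\}$. At the start, each refinement consists of one active piece, the elements of $U$ are free, and all other elements are fixed at $0$.

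Let $Q$ be the polytope of all $y\in[0,1]^E$ that take the fixed values and satisfy each requirement in all active pieces of its refinement. Initially $\frac12\one_U\in Q$. While a free element remains, choose a vertex $y$ of $Q$ and perform one of the following operations.
\begin{description}
\item[Fix.] If $e$ is free and $y_e\in\{0,1\}$, fix $e$ at $y_e$.
\item[Split.] If an active piece has a nonempty proper subset that is tight for its requirement, split it along that subset into two active pieces.
\item[Retire.] If an active piece has at most $4$ free elements, retire it.
\end{description}
By Lemma \ref{basic}(b), $y$ belongs to the new polytope. So $Q$ stays nonempty.

Suppose that there are $n\geq1$ free elements and no operation applies. Then all free coordinates lie strictly between $0$ and $1$. Each active piece contributes at most one nontrivial tight inequality, namely the one for its whole ground set. Each of the four refinements has at most $n/5$ active pieces. Hence fewer than $n$ inequalities are tight, which is impossible at a vertex.

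Thus some operation always applies. Each operation can be performed only $O(|E|)$ times, so eventually every element is fixed. Retire all remaining pieces, and let $W\subseteq U$ be the set of elements fixed at $1$. When a piece was retired, the current vector satisfied its requirement, and this vector differs from $\one_W$ in at most $4$ coordinates of the piece. By Lemma \ref{basic}(c) and (a), both $W$ and $U\setminus W$ are $(q/2-4)$-spanning in $M_1$ and $M_2$.
\end{proof}

\begin{corollary}\label{blocks}
Let $t$ be a power of $2$. If $E$ is $q$-spanning in $M_1$ and $M_2$, then $E$ can be partitioned into $t$ sets, each of which is $(q/t-8)$-spanning in $M_1$ and $M_2$.
\end{corollary}

\begin{proof}
This is clear for $t=1$. To pass from $t$ to $2t$, apply Theorem \ref{halving} to each part and note that $\frac12(q/t-8)-4=q/(2t)-8$.
\end{proof}

\subsection{Proof of Theorem \ref{rounding}}

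The process is like the previous one. The difference is that no requirement for $N_1$ or $N_2$ may be abandoned while it involves a free element.

\begin{proof}
Put $\alpha_1=1+1/s$ and $\alpha_2=1$. For $i=1,2$ we keep a refinement $\cN_i$ of $N_i$ and a refinement $\cM_i$ of $M_i$. At the start, each consists of one active piece and all elements are free. We maintain the following property.
\begin{itemize}
\item[$(*)$] The active pieces of $\cN_i$ contain only free elements. Every retired piece of $\cN_i$ consists of one fixed element, and it has rank $0$ if that element is fixed at $0$.
\end{itemize}
Let $Q$ be the polytope of all $y\in[0,1]^E$ that take the fixed values and satisfy, for $i=1,2$:
\begin{itemize}
\item $y$ is $\alpha_i$-spanning in every active piece of $\cN_i$;
\item $\one_E-y$ is $q$-spanning in every active piece of $\cM_i$.
\end{itemize}
Initially $x\in Q$. While a free element remains, choose a vertex $y$ of $Q$ and perform one of the following operations.
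\begin{description}
\item[Fix.] If $e$ is free and $y_e\in\{0,1\}$, fix $e$ at $y_e$. For $i=1,2$, let $N$ be the piece of $\cN_i$ containing $e$, and let $S$ be its ground set. If $S\neq\{e\}$, split $N$ along $S\setminus\{e\}$ when $y_e=1$, and along $\{e\}$ when $y_e=0$. In every case, retire the piece with ground set $\{e\}$.
\item[Split.] If an active piece of any of the four refinements has a nonempty proper subset that is tight for its requirement, split it along that subset into two active pieces.
\item[Retire.] If an active piece of $\cM_1$ or $\cM_2$ has at most $12s$ free elements, retire it.
\end{description}

We check that these operations preserve $(*)$ and keep $y$ in $Q$. Consider Fix. If $y_e=1$, the piece that stays active is $N/e$, and the first assertion of Lemma \ref{basic}(b) applies. If $y_e=0$, then $0\geq\alpha_ih_N(\{e\})$. So $h_N(\{e\})=0$ and $\{e\}$ is tight. The retired piece therefore has rank $0$, and the second assertion of Lemma \ref{basic}(b) applies to the piece that stays active. For Split we use Lemma \ref{basic}(b) directly. Retire only removes constraints.

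\medskip
\noindent{\bf Claim:} If a free element remains, then some operation applies.
\medskip

Suppose not. Let $F$ be the set of free elements and $n=|F|\geq1$. Then $0<y_e<1$ for all $e\in F$, and the only nonempty set that can be tight in an active piece is its whole ground set. Call an active piece \textit{tight} if its ground set is tight. Since $y$ is a vertex, the four refinements together have at least $n$ tight pieces.

Consider a tight piece of $\cN_i$ with ground set $S$ and rank $\rho$. By $(*)$ we have $S\subseteq F$, so
$$0<y(S)=\alpha_i\rho<|S|.$$
Hence $\rho\geq1$ and $|S|\geq2$. If $S=\{e,f\}$, then $\rho=1$ and
\begin{equation}\label{eq:link}
y_e+y_f=\alpha_i.
\end{equation}

Define an auxiliary multigraph $H$ on the vertex set $F$, with an edge $ef$ of \textit{type $i$} for each tight piece of $\cN_i$ with ground set $\{e,f\}$. Every vertex meets at most one edge of each type.

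Let $e_0,e_1,e_2,\ldots$ be a walk in $H$ whose edges alternate in type. By \eqref{eq:link}, the differences $y_{e_{2j+2}}-y_{e_{2j}}$ are either all equal to $1/s$ or all equal to $-1/s$. If the walk had $2s$ edges, we would get $|y_{e_{2s}}-y_{e_0}|=1$. This is impossible, as both values lie in $(0,1)$. A cycle in $H$, including a pair of parallel edges, would give arbitrarily long alternating walks. Therefore every component of $H$ is a path with at most $2s$ vertices.

Let $a$ be the number of edges of $H$. Then $H$ has $n-a$ components, and so
$$n-a\geq\frac{n}{2s}.$$
Let $b$ be the total number of tight pieces of $\cN_1$ and $\cN_2$ with at least three elements. Every element of $F$ lies in one piece of each refinement, so $2a+3b\leq2n$. It follows that
$$a+b\leq n-\frac{n-a}{3}\leq n-\frac{n}{6s}.$$
Finally, every active piece of $\cM_1$ or $\cM_2$ has at least $12s+1$ free elements. The total number of tight pieces is therefore at most
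$$n-\frac{n}{6s}+\frac{2n}{12s+1}<n.$$
This contradiction proves the claim.

\medskip
After $O(|E|)$ operations every element is fixed. Let $J$ be the set of elements fixed at $1$. By $(*)$, $J$ is $1$-spanning in every piece of $\cN_i$. So $J$ is spanning in $N_i$ by Lemma \ref{basic}(a).

Retire the remaining pieces of $\cM_1$ and $\cM_2$. When a piece of $\cM_i$ was retired, $\one_E-y$ was $q$-spanning in it, and $y$ differed from $\one_J$ in at most $12s$ of its coordinates. By Lemma \ref{basic}(c) and (a), $E\setminus J$ is $(q-12s)$-spanning in $M_i$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

We need to bound from both sides the number of disjoint common spanning sets that $k$ disjoint bases in each matroid guarantee.

\medskip
\noindent{\bf Upper Bound:} We use the standard example formed by $K_4$ and its three perfect matchings (see \cite[Chapter 42]{Schrijver}), with parallel edges added.

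\begin{proposition}\label{upper}
For every $k\geq2$, we have $g(k)\leq k-1$.
\end{proposition}

\begin{proof}
Take a triangle $u_1u_2u_3$ and join a new vertex $v$ to each $u_j$ by $k-1$ parallel edges. Let $M_1$ be the graphic matroid of this multigraph. Its $3k$ edges split into $k$ spanning trees: two paths that form a copy of $K_4$, and $k-2$ stars centered at $v$. Let $C_j$ consist of the edges $vu_j$ and the triangle edge opposite $u_j$. Let $M_2$ be the partition matroid whose bases take one edge from each of $C_1,C_2,C_3$. Since $|C_j|=k$, it also has $k$ disjoint bases.

If there were $k$ disjoint common spanning sets, they would be common bases and would partition the edges. A base of $M_2$ with exactly one or three triangle edges is a cycle. So every common base contains an even number of triangle edges. This is impossible, because there are three triangle edges in all.
\end{proof}

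For the lower bound, Section \ref{sec:tech} shows how to remove one batch of common spanning sets, and Section \ref{sec:lower} iterates this step. Section \ref{sec:alg} treats the running time.

\subsection{Technical lemma}\label{sec:tech}

\begin{lemma}\label{batch}
Let $k,s,t$ be positive integers such that $t$ is a power of $2$ and $k\geq t(s+9)$. Suppose that $M_1$ and $M_2$ each have $k$ disjoint bases. Then there are disjoint common spanning sets $J_1,\ldots,J_t$ such that $E\setminus(J_1\cup\cdots\cup J_t)$ is $(k-k/s-12s)$-spanning in $M_1$ and $M_2$.
\end{lemma}

\begin{proof}
By Theorem \ref{edmonds}, $E$ is $k$-spanning in both matroids. Since $k/t-8\geq s+1$, Corollary \ref{blocks} and Theorem \ref{edmonds} give a partition $E=E_1\cup\cdots\cup E_t$ in which every part contains $s+1$ disjoint bases of $M_1$ and $s+1$ disjoint bases of $M_2$. For $i=1,2$, let
$$N_i=(M_i|E_1)\oplus\cdots\oplus(M_i|E_t).$$
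Then $N_i$ has $s+1$ disjoint bases. Hence $x=\frac1s\one_E$ is $(1+1/s)$-spanning in $N_1$ and $N_2$. Moreover, $\one_E-x=(1-1/s)\one_E$ is $(k-k/s)$-spanning in $M_1$ and $M_2$.

Let $J$ be the set given by Theorem \ref{rounding}, and put $J_j=J\cap E_j$. Since $J$ is spanning in $N_i$, the set $J_j$ is spanning in $M_i|E_j$. Since $E_j$ contains a base of $M_i$, the set $J_j$ is spanning in $M_i$. The assertion about $E\setminus J$ is the remaining conclusion of Theorem \ref{rounding}.
\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{main}}\label{sec:lower}

\begin{proposition}\label{lower}
For every $k\geq1$, we have $g(k)\geq k-63k^{2/3}$.
\end{proposition}

\begin{proof}
We use induction on $k$. Put $c=k^{1/3}$. The bound is trivial if $c\leq63$, so assume that $c>63$. Let $M_1$ and $M_2$ each have $k$ disjoint bases.

Choose a power of two $t$ with $c^2\leq t<2c^2$, and let $s=\lfloor k/t\rfloor-9$. Since $c/2<k/t\leq c$, we have
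$$\frac c3\leq\frac c2-10<s\leq c-9\qquad\text{and}\qquad t(s+9)\leq k<t(s+10).$$
By Lemma \ref{batch}, there are $t$ disjoint common spanning sets such that the set $E'$ of unused elements is $k'$-spanning in both matroids, where
$$k'=\lfloor k-k/s-12s\rfloor.$$
The choice of $s$ and $t$ gives
$$t\leq\frac ks<t+\frac{10t}{s}\leq t+\frac{30t}{c}\qquad\text{and}\qquad 12s+1\leq12c\leq\frac{12t}{c}.$$
Consequently,
\begin{equation}\label{eq:kprime}
k-t-\frac{42t}{c}\leq k'\leq k-t.
\end{equation}
In particular, $k'\geq c^3-2c^2-84c\geq1$. By Theorem \ref{edmonds}, $E'$ contains $k'$ disjoint bases of each $M_i$. So the induction hypothesis applies to $M_1|E'$ and $M_2|E'$, and their common spanning sets are also spanning in $M_1$ and $M_2$.

By concavity, $(k-t)^{2/3}\leq k^{2/3}-2t/(3c)$. Together with \eqref{eq:kprime}, this gives
\begin{align*}
\kappa(M_1,M_2)&\geq t+k'-63(k')^{2/3}\\
&\geq k-\frac{42t}{c}-63(k-t)^{2/3}\\
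&\geq k-\frac{42t}{c}-63k^{2/3}+\frac{42t}{c}\\
&=k-63k^{2/3}.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of the algorithmic statement in Theorem \ref{main}}\label{sec:alg}

The construction applies Lemma \ref{batch} at most $k\leq|E|$ times. Each application uses Theorem \ref{halving} fewer than $k$ times and Theorem \ref{rounding} once, and each of these processes performs $O(|E|)$ operations. It remains to carry out one operation in polynomial time.

Every piece is a minor of $M_i$ or $N_i$, so its rank function can be evaluated with the given oracles. The levels $q$ and $\alpha_i$ are rational numbers with $O(\log k)$ bits, and a requirement with a nonpositive level can be omitted. For $q>0$, the function $X\mapsto z(X)-q\,h_M(X)$ is submodular. We can therefore separate over $Q$ by submodular function minimization, and find a vertex of $Q$ by the ellipsoid method. Both take polynomial time \cite{GLS}. To find a tight nonempty proper subset of a piece, we minimize the same function over the sets that contain $e$ and avoid $f$, for each ordered pair $e,f$ of distinct elements of the piece. The conditions for Fix and Retire are checked directly.

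With Propositions \ref{upper} and \ref{lower}, this completes the proof of Theorem \ref{main}.\qed

\end{document}
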